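\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\A}{{\bf A}}
\newcommand{\M}{{\bf M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}

\title{Harmonic spinors on compact locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

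\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Bunke/Olbrich \cite{BO} study odd-dimensional
hyperbolic manifolds. There the dimension of the kernel of a Dirac operator
appears as the order of a Selberg zeta function at the origin. We are
concerned with the question, not treated in \cite{BO}, whether this kernel
can be non-zero. More generally, which symmetric spaces $X$ of non-compact
type have a compact spin quotient carrying a harmonic spinor?

Harmonic spinors can often be created by varying the metric (Hitchin
\cite{Hi}, B\"ar \cite{Ba}), but a generic metric has only those forced by
the index theorem (Ammann/Dahl/Humbert \cite{ADH}). For locally symmetric
metrics the index is of little use. By Goette/Semmelmann \cite{GS} and the
proportionality principle, the $\hat A$-genus of a compact quotient of an
irreducible $X$ vanishes unless $X$ belongs to $SU(p,q)$ with $p+q$ odd.
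Harmonic spinors on hyperbolic surfaces come from theta characteristics
\cite{Hi}. The first closed hyperbolic $4$-manifold with harmonic spinors was
found by Ratcliffe/Ruberman/Tschantz \cite{RRT}. They applied the $G$-spin
theorem to the Davis manifold and computed the signs of the fixed points.
In dimension three Lin/Lipnowski \cite{LL} detect kernels after twisting with
flat line bundles. To our knowledge, the existence of untwisted examples has
been open for hyperbolic manifolds of each dimension $n\ge3$, $n\neq4$.

We show that {\it every} symmetric space of non-compact type has compact spin
quotients with harmonic spinors. In fact it has a sequence of quotients $M_j$
with injectivity radius tending to infinity and
$$\dim\ker D_{M_j}\ \ge\ c\,\vol(M_j)^{1/2},\qquad c>0$$
(Theorem \ref{main} and Corollary \ref{all}). Moreover, every closed
arithmetic hyperbolic manifold of simplest type has finite coverings on which
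the dimension of the kernel grows linearly with the volume (Theorem
\ref{linear}). This is the largest possible order. We do not claim that an
arbitrary compact quotient has a covering with harmonic spinors.

Our method resembles that of \cite{BO}, which is to choose a virtual $K$-type, built from
the spinor representation, according to its restriction to the group $\M$ of
holonomies of closed geodesics. This restriction decides what remains of the
trace formula. In \cite{BO} one $\M$-type and its Weyl conjugate remain. We
want nothing to remain, so that the trace formula sees only the kernel and
the elements of finite order. For odd-dimensional hyperbolic space this is
impossible with the connected group, since the restriction map is injective
(\cite{BO}, Proposition 2.1). It becomes possible, for every $X$, once the
geodesic symmetry is adjoined to $K$.

The resulting formula is a case of the fixed point formula of Atiyah/Bott
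\cite{AB}. Its algebraic counterpart is the twisted Dirac index of
Barbasch/Pand\v zi\'c/Trapa \cite{BPT}. Automorphisms of this kind, and the
description of their fixed points by non-abelian cocycles, were used by
Rohlfs/Speh \cite{RS} to produce cohomology. For the de Rham complex every
isolated fixed point of an isometry counts with the sign $+1$. For spinors the
contributions may cancel, and our main task is to prevent this.

The plan is the following. We first derive the trace formula and single out a
condition on the lattice, called coherence, under which all fixed points
contribute the same number. We then construct coherent lattices. The point is
to compose the geodesic symmetry with a rotation of finite order, so that its
centralizer becomes a product of norm one tori. Coherence then follows from
Hilbert reciprocity. Next we estimate the kernel in coverings. Finally we use
the lifts of \cite{BO} to obtain zeros of Selberg zeta functions at the origin.

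\section{The trace formula}
\subsection{The spinor representation and the geodesic symmetry}

Let $X$ be an irreducible symmetric space of non-compact type and of dimension
$n$. Let $\g=\kk\oplus\pp$ be the Cartan decomposition of the Lie algebra of
its isometry group at a point $o$. Let $G_0$ be the group of real points of
the simply connected algebraic group with Lie algebra $\g$. It is connected.
If the isotropy representation of its maximal compact subgroup lifts to
$Spin(\pp)$, we put $G:=G_0$ and speak of case (a). Otherwise we are in case
(b), and $G$ is the connected double covering of $G_0$ for which the lift
exists. We write $X=G/K$. The Cartan involution $\theta$ acts on $G$ and fixes
$K$ pointwise. For real hyperbolic space we have $G=G_0=Spin(n,1)$.

Let $s$ be the spinor representation of $Spin(\pp)$, of dimension $2^{[n/2]}$,
viewed as a representation of $K$.

\begin{lem}\label{char}
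For $k\in K$ we have
$(\tr s(k))^2=2^{2[n/2]-n}\det(1+\Ad(k)_{\pp})$.
\end{lem}
\pf
If $\varphi_1,\dots,\varphi_{[n/2]}$ are the rotation angles of $\Ad(k)_\pp$,
then $\tr s(k)=\pm\prod_j2\cos(\varphi_j/2)$. The determinant equals
$\prod_j4\cos^2(\varphi_j/2)$, with an extra factor $2$ if $n$ is odd.
$\Box$\medskip

The group $K\times\{1,\theta\}$ acts on $\pp$, with $\theta$ acting by $-1$.
Let $\epsilon$ be the sign character of $\{1,\theta\}$. By the lemma, the
character of the virtual representation $s\otimes(1-\epsilon)$ vanishes at
every element which fixes a non-zero vector of $\pp$. In the language of
\cite{BO} it is a lift of the zero $\M$-type. This is why no closed geodesic
will appear below.

Fix a non-zero finite-dimensional unitary representation $\tau$ of $K$.
Ordinary spinors correspond to $\tau=1$. If $\Gamma\subset G$ is a
torsion-free cocompact lattice, then $M=\Gamma\backslash X$ is a closed spin
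manifold. Its $\tau$-twisted spinors are the functions
$f:\Gamma\backslash G\to s\otimes\tau$ with $f(xk)=k^{-1}f(x)$. The Dirac
operator is
$$D_Mf=\sum_{i=1}^nc(X_i)X_if\ ,$$
where $(X_i)$ is an orthonormal basis of $\pp$, acting by left invariant
vector fields, and $c$ is the Clifford multiplication.

\subsection{The contribution of the fixed points}

Let $t\in K$ and an even number $N$ satisfy
\begin{equation}\label{condt}
t^N=1,\qquad\det(1+\Ad(t)_\pp)\neq0,\qquad\tr\tau(t)\ne0\ .
\end{equation}
The automorphism $\alpha(x):=t\theta(x)t^{-1}$ of $G$ satisfies $\alpha^N=1$.
It acts on $X$, and in exponential coordinates this action is $-\Ad(t)_\pp$.
Thus $o$ is its only fixed point. By Lemma \ref{char}
$$C(t):=\frac{\tr(s\otimes\tau)(t^{-1})}{\det(1+\Ad(t)_\pp)}\ \neq\ 0\ .$$
We call $x$ a {\it cocycle} if $x\,\alpha(x)\cdots\alpha^{N-1}(x)=1$, and we
put $p(h):=h\,\alpha(h)^{-1}$.

\begin{ddd}
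A torsion-free cocompact lattice $\Gamma\subset G$ is called coherent if
$\alpha(\Gamma)=\Gamma$ and every cocycle in $\Gamma$ belongs to $p(G)$.
\end{ddd}

Coherence passes to $\alpha$-invariant subgroups of finite index.
Let $\Gamma$ be coherent, let $\Gamma'\subset\Gamma$ be normal,
$\alpha$-invariant and of finite index, and put $M':=\Gamma'\backslash X$.
For $\delta\in\Gamma$ the formula
$$(\Theta_\delta f)(x):=f(\delta\,t\,\theta(x))$$
defines a unitary operator on the twisted spinors of $M'$. Let $\phi(\delta)$
be the number of fixed points of the isometry $\delta\circ\alpha$ of $M'$.
It only depends on $\delta\Gamma'$, and $\phi(1)\ge1$.

\begin{prop}\label{trace}
All fixed points of $\delta\circ\alpha$ are isolated, and
$$\Tr(\Theta_\delta|_{\ker D_{M'}})=C(t)\,\phi(\delta)\ .$$
In particular, $\dim\ker D_{M'}\ge|C(t)|\,\phi(1)>0$.
\end{prop}
\pf
Since $\theta X_i=-X_i$, the operator $\Theta_\delta$ anticommutes with
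$D=D_{M'}$. It interchanges the eigenspaces for $\lambda$ and $-\lambda$.
Hence for all $u>0$
\begin{equation}\label{heat}
\Tr(\Theta_\delta|_{\ker D})=\Tr(\Theta_\delta e^{-uD^2})\ .
\end{equation}
Let $xK$ represent a fixed point. Then $\gamma\alpha(x)K=xK$ for some
$\gamma\in\Gamma'\delta$. The element
$\gamma\alpha(\gamma)\cdots\alpha^{N-1}(\gamma)$ of $\Gamma$ fixes $xK$, so it
is trivial. By coherence $\gamma=p(h)$ with $h\in G$. Now $h^{-1}xK$ is fixed
by $\alpha$, and therefore $xK=hK$. Since $\gamma t\theta(h)=ht$, we have for
$Y\in\pp$
$$(\Theta_\delta f)(h\exp Y)=f(ht\exp(-Y))=t^{-1}f(h\exp(-\Ad(t)Y))\ .$$
Thus at each fixed point the differential of the isometry is $-\Ad(t)_\pp$,
and the action on the fibre is $(s\otimes\tau)(t^{-1})$.

For an isometry with isolated fixed points the right hand side of (\ref{heat})
converges, as $u\to0$, to a sum over these points. Each term is the trace on
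the fibre divided by $|\det(1-\mbox{differential})|$ (\cite{BGV}, Section
6.2). Here each term equals $C(t)$. $\Box$

\section{Coherent lattices}\label{arith}
\subsection{The rational structure}

Let $\ttt\subset\kk$ be maximal abelian. Its centralizer $\mathfrak h$ in the
complexification $\g^c$ is a Cartan subalgebra. We put
$$r:=\dim\ttt,\qquad l:=\dim_\C\mathfrak h,\qquad d:=\dim\g\ .$$
We choose a $\theta$-stable system of simple roots containing at most one
non-compact imaginary root (\cite{Kn1}, Theorem 6.96; if $\g$ is complex, there
are no imaginary roots). Then $\theta$ has $r$ orbits on the $l$ simple roots.
In particular $2r\ge l$.

Let $x\mapsto\bar x$ be the conjugation of $\g^c$ with respect to the compact
form $\uu:=\kk\oplus\imath\pp$. We choose Chevalley generators $e_i,f_i,h_i$
such that $\bar e_i=-f_i$ and $\theta e_i=\pm e_{\theta(i)}$, with the sign $+$
whenever $\theta(i)\ne i$. For an orbit $j=\{i,\theta(i)\}$ we set
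$$E_j:=\begin{cases}
e_i&\mbox{if }\theta(i)=i,\\
e_i+e_{\theta(i)}&\mbox{if the two roots are orthogonal},\\
[e_i,e_{\theta(i)}]&\mbox{if they are adjacent},
\end{cases}
\qquad H_j:=\sum_{i'\in j}h_{i'}\ .$$
Then $(E_j,H_j,-\bar E_j)$ is an $sl_2$-triple, $E_j$ is a weight vector for
$\ttt$, and $\theta E_j=\pm E_j$. The triple spans a subalgebra which meets
$\g$ in $su(2)$ if the sign is $+$, and in $sl(2,\R)$ otherwise. The $H_j$
form a basis of the $\theta$-invariant part of the coroot lattice.

\begin{lem}\label{pi1}
The group $\pi_1(G_0)$ is cyclic. If it is non-trivial, then $\g^c$ is simple
and has a long non-compact imaginary root.
\end{lem}
\pf
The loops $\exp(2\pi\imath xH_j)$, $0\le x\le1$, generate the fundamental group
of the torus $\exp\ttt\subset G_0$, hence that of $G_0$. If $\theta E_j=E_j$,
the loop factors through $SU(2)$ and is contractible. An adjacent pair occurs
only in type $A_{2m}$, where it is unique and no simple root is fixed by
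$\theta$. So there is at most one $j$ with $\theta E_j=-E_j$, and $\pi_1(G_0)$
is cyclic.

If $\pi_1(G_0)\neq1$, then there is such a $j$, and $E_j$ belongs to a
non-compact imaginary root. Thus $\g$ is not complex. If $r<l$, all roots have
the same length and are counted as long. If $r=l$, the coroots of the long
roots generate the coroot lattice, so these roots cannot all be compact.
$\Box$\medskip

We fix $t\in\exp\ttt\subset K$ of finite order $m$ such that $\tr\tau(t)\ne0$,
and such that $t$ has an eigenvalue different from $\pm1$ on each weight space
of $\ttt$ in $\g^c$ of non-zero weight. This is possible since the elements of
finite order are dense in the torus. With $N:=8m$ the conditions
(\ref{condt}) hold. The fixed algebra of $\alpha$ in $\g$ is exactly $\ttt$.

We now apply the construction of Borel \cite{Bo} over the field
$$F:=\Q(\cos(2\pi/N))\neq\Q\ .$$
Put $L:=F(\imath)=\Q(e^{2\pi\imath/N})$. Choose a real place $v_0$ of $F$ and
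an element $a\in F$ which is negative at $v_0$ and positive at the other real
places. Let $\uu_\Q$ be the intersection of $\uu$ with the Lie algebra over
$\Q(\imath)$ generated by the $e_i,f_i$. It is a $\theta$-stable rational form
of $\uu$, with eigenspaces $\uu_\Q^\pm$. Let $\cG$ be the simply connected
$F$-group with Lie algebra
$$(\uu_\Q^+\otimes F)\ \oplus\ \sqrt a\,(\uu_\Q^-\otimes F)\ .$$
Then $\cG(F_{v_0})=G_0$, and $\cG(F_v)$ is compact for the other real places.
In particular $\cG$ is anisotropic, and its congruence subgroups are cocompact
lattices in $G_0$. For this and the other standard facts on arithmetic groups
see \cite{PR}. The involution $\theta$ is defined over $F$.

Let $\cS\subset\cG$ be the $F$-torus whose Lie algebra is spanned by the
$\imath H_j$. Each triple above gives an $F$-homomorphism $\cH_j\to\cG$, where
$\cH_j$ is a form of $SL_2$. Let $\cS_j\subset\cH_j$ be the torus with
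cocharacter $H_j$. This cocharacter is defined over $L$ and changes its sign
under the conjugation of $L/F$. Hence
\begin{equation}\label{torus}
\cS=\prod_j\cS_j,\qquad\cS_j\cong\mbox{the norm one torus of }L/F\ .
\end{equation}
All $N$-torsion points of these tori are therefore rational over $F$. In
particular $\alpha$ defines an $F$-automorphism of $\cG$. The fixed group of a
semisimple automorphism of a simply connected group is connected (Steinberg
\cite{St}, Section 8). So the fixed group of $\alpha$ is $\cS$.

\subsection{The reciprocity argument}

Let $\A$ and $\A_f$ be the rings of adeles and of finite adeles of $F$.

\begin{prop}\label{hasse}
Let $J_1\subset\cG(\A_f)$ be a compact open subgroup. There is an
$\alpha$-invariant compact open subgroup $J_2\subset J_1$ such that
$\Gamma_0:=\cG(F)\cap J_2$ is torsion-free, and every cocycle
$\gamma\in\Gamma_0$ has the form
$$\gamma=p(h),\qquad h\in\cG(F)\cap J_1\,\cS(\A_f)\ .$$
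\end{prop}
\pf
Let $Z\subset\cG$ be the closed subvariety of cocycles. The group $\cG$ acts on
it by $x\mapsto hx\alpha(h)^{-1}$. A finite group has no first cohomology with
coefficients in a vector space of characteristic zero. By Weil's argument
\cite{We} all orbits are therefore open in $Z$, and hence also closed. Let
$Y$ be the orbit of $1$. The map $p:\cG\to Y$ is an $\cS$-torsor.

This map is smooth, so it is open on $F_v$-points. Since $\cS$ is connected,
the theorem of Lang and Hensel's lemma show that it is surjective on
$v$-integral points for almost all $v$. Thus $p(J_1)$ is a neighbourhood of $1$
in $Y(\A_f)$. As $Y$ is closed in $\cG$, we can choose $J_2\subset J_1$ with
$J_2\cap Y(\A_f)\subset p(J_1)$. By shrinking $J_2$ at one place we achieve
that $\Gamma_0$ is torsion-free and does not meet the closed set
$Z\setminus Y$. Finally we replace $J_2$ by the intersection of its images
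under the powers of $\alpha$.

Let $\gamma\in\Gamma_0$ be a cocycle. Then $\gamma\in Y(F)$, and
$P:=p^{-1}(\gamma)$ is an $\cS$-torsor over $F$. We have $\gamma=p(k)$ for some
$k\in J_1$, so $P$ has a point at every finite place.

Let $v\ne v_0$ be real. Take $h\in P(\C)$ and write $h=x\exp(y)$ with
$x\in\cG(F_v)$ and $y\in\imath\uu$. Its conjugate $\bar h=x\exp(-y)$ also lies
in $P(\C)$. Hence $\bar h^{-1}h=\exp(2y)$ is fixed by $\alpha$. By the
uniqueness of the polar decomposition so is $y$. Thus $p(x)=\gamma$, and $P$
has a point at $v$.

By (\ref{torus}) the class of $P$ lies in
$H^1(F,\cS)=(F^*/N_{L/F}L^*)^r$. Its components are local norms at all places
except possibly $v_0$. By Hilbert reciprocity they are local norms at $v_0$,
too. By Hasse's norm theorem they are global norms. So there is $h\in\cG(F)$
with $p(h)=\gamma$. From $p(h)=p(k)$ we get $k^{-1}h\in\cS(\A_f)$.
$\Box$\medskip

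In case (a) the lattice $\Gamma_0\subset G$ is already coherent.

\subsection{The metaplectic case}

Assume now case (b). We have to lift $\Gamma_0$ to $G$ in such a way that no
signs appear. We use the following results of Brylinski/Deligne (\cite{BD},
Theorem 4.7 and Section 10).
\begin{enumerate}
\item The central extensions by ${\bf K}_2$ of a simply connected semisimple
group over a field are classified by the Weyl and Galois invariant integral
quadratic forms on the coroot lattice. The classification is compatible with
pull-back, and the extensions have no non-trivial automorphisms.
\item Over $F$ such an extension yields, functorially and by means of the
Hilbert symbols, a topological central extension of the adelic group by
$\{\pm1\}$, together with a splitting over the rational points.
\end{enumerate}
We take the form with value $1$ on the coroots of the long roots. Let
$\hat G\to\cG(\A)$ be the resulting covering, and let $h\mapsto\hat h$ be the
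splitting over $\cG(F)$. By 1.\ and 2.\ the automorphism $\alpha$ lifts to an
automorphism $\hat\alpha$ of $\hat G$. It satisfies $\hat\alpha^N=1$ and is
compatible with the splitting.

\begin{lem}\label{meta}
The preimage of $G_0$ in $\hat G$ is $G$, and $\hat\alpha$ acts on it by
$\alpha$. On the preimage of $\cS(\A)$ the automorphism $\hat\alpha$ is the
identity.
\end{lem}
\pf
The root provided by Lemma \ref{pi1} gives a homomorphism $SL_2\to\cG$ over
$F_{v_0}=\R$. The pulled back form has value $1$ on the coroot. It defines
Matsumoto's extension, which induces the connected double covering of
$SL(2,\R)$. Hence the preimage of $G_0$ is connected. Since $\pi_1(G_0)$ is
cyclic, there is only one connected double covering, namely $G$. An
automorphism of $G_0$ has at most one lift to it.

We have $\alpha E_j=\zeta E_j$ with $\zeta^{2m}=1$. Choose an $N$-th root of
unity $z$ with $z^4=\zeta$, and put $y_j:=H_j(z)\in\cS_j(F)$. Then $\alpha$
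induces on $\cH_j$ the conjugation by $y_j^2$. By 1., applied to $\cH_j$, the
lift of $\alpha$ acts on the pulled back extension by the same conjugation.
Commutators of lifts define a bimultiplicative pairing on the abelian group
$\cS_j(\A)$ with values in $\{\pm1\}$. A square pairs trivially with
everything. Thus $\hat\alpha$ is the identity over each $\cS_j(\A)$, and the
claim follows from (\ref{torus}). $\Box$

\begin{theorem}\label{coh}
In both cases (a) and (b) there is a coherent lattice $\Gamma\subset G$ which
projects isomorphically onto a congruence subgroup $\Gamma_0\subset\cG(F)$.
\end{theorem}
\pf
Only case (b) remains. The preimage in $\hat G$ of a compact open subgroup of
$\cG(\A_f)$ is profinite. It contains an open subgroup which does not contain
$-1$, and we may take this subgroup to be $\hat\alpha$-invariant. Let $J_1$ be
its image. The product $G_c$ of the compact real factors is simply connected,
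so the covering splits uniquely over it. The preimages of $G_0$, $G_c$ and
$\cG(\A_f)$ commute with each other, because $G_0$ and $G_c$ are connected.
We obtain an $\alpha$-equivariant splitting
$$\kappa:G_c\times J_1\longrightarrow\hat G$$
whose image commutes with $G$.

Let $\Gamma_0$ be given by Proposition \ref{hasse}. For $h\in\cG(F)$ let $h'$
denote its component away from $v_0$. For $\gamma\in\Gamma_0$ define
$\tilde\gamma\in G$ by
$$\hat\gamma=\tilde\gamma\,\kappa(\gamma')\ .$$
Then $\gamma\mapsto\tilde\gamma$ is an $\alpha$-equivariant homomorphism which
lifts the inclusion $\Gamma_0\subset G_0$. Let $\Gamma$ be its image.

If $\tilde\gamma$ is a cocycle, then so is $\gamma$. Hence $\gamma=p(h)$, where
$h\in\cG(F)$ and $h'=ky$ with $k\in G_c\times J_1$, $y\in\cS(\A_f)$.
In particular $\gamma'=p(k)$. Choose a lift $\tilde y\in\hat G$ of $y$ and write
$\hat h=\tilde h\,\kappa(k)\,\tilde y$ with $\tilde h\in G$. By Lemma
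\ref{meta} we have $\hat\alpha(\tilde y)=\tilde y$, and therefore
$$\hat\gamma=\hat h\,\hat\alpha(\hat h)^{-1}
=p(\tilde h)\,\kappa(p(k))=p(\tilde h)\,\kappa(\gamma')\ .$$
Thus $\tilde\gamma=p(\tilde h)$. $\Box$

\section{Harmonic spinors}
\subsection{Congruence coverings}

Theorem \ref{coh} and Proposition \ref{trace} already give a quotient with
non-zero kernel. We now let the deck group of a congruence covering act on the
kernel. Recall that $r$ is the rank of $K$, that $l$ is the rank of $\g^c$,
and that $d=\dim G$.

\begin{theorem}\label{main}
Let $X$ be an irreducible symmetric space of non-compact type and let $\tau$
be a non-zero finite-dimensional unitary representation of $K$. There are a
closed spin manifold $M=\Gamma\backslash X$, finite coverings $M_j\to M$ with
injectivity radius tending to infinity, and $c>0$, such that the
$\tau$-twisted Dirac operators satisfy
$$\dim\ker D_{M_j}\ge c\,\vol(M_j)^\beta,\qquad
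\beta:=\frac12+\frac{2r-l}{2d}\ \ge\ \frac12\ .$$
\end{theorem}
\pf
Let $\Gamma\cong\Gamma_0$ be as in Theorem \ref{coh}. Over $L(\sqrt a)$ the
group $\cG$ is the Chevalley group defined by the $e_i,f_i$. Let $q$ run
through the large rational primes which split completely in this field, and
reduce modulo a prime above $q$. By strong approximation we get an
$\alpha$-equivariant surjection of $\Gamma$ onto the finite Chevalley group
$Q:=\cG({\bf F}_q)$. Let $\Gamma_q$ be its kernel,
$M_q:=\Gamma_q\backslash X$, and $V:=\ker D_{M_q}$. Then $\vol(M_q)=O(q^d)$.
The $\Gamma_q$ are normal, and each $\gamma\ne1$ lies in only finitely many of
them. So the injectivity radius of $M_q$ tends to infinity.

The automorphism $\alpha$ preserves the standard Borel subgroup $B=TU$ of $Q$.
The simple coroots identify $T$ with $({\bf F}_q^*)^l$, and $\alpha$ acts on
$T$ by the permutation $\theta$ of the coordinates. The group $Q$ acts on $V$
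by $(L_\delta f)(x):=f(\delta^{-1}x)$, and
$$\Theta_\delta=\Theta_1L_\delta^{-1},\qquad
L_\delta\Theta_1=\Theta_1L_{\alpha(\delta)}\ .$$
For a character $\chi$ of $T=B/U$ let $V^\chi\subset V$ be the subspace on
which $B$ acts by $\chi$. The projection onto it is
$P_\chi=|B|^{-1}\sum_{b\in B}\chi(b)L_b^{-1}$. Proposition \ref{trace} gives
\begin{equation}\label{fourier}
\Tr(\Theta_1P_\chi)=\frac{C(t)}{|B|}\sum_{y\in T}\chi(y)\psi(y),
\qquad\psi(y):=\sum_{x\in U}\phi(yx)\ .
\end{equation}

Since $\phi\ge0$ and $\phi(1)>0$, the function $\psi$ is not zero.
If $\phi(yx)\neq0$, then $yx$ is the reduction of a cocycle, as we saw in the
proof of Proposition \ref{trace}. Projecting to $T$ we get
$(y\,\theta(y))^{N/2}=1$. The permutation $\theta$ has $r$ orbits, $l-r$ of
them of length two. So the support of $\psi$ has at most $N^r(q-1)^{l-r}$
elements. For a non-zero function on a finite abelian group, the sizes of its
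support and of the support of its Fourier transform have product at least the
order of the group. Thus (\ref{fourier}) is non-zero for at least
$N^{-r}(q-1)^r$ characters $\chi$. For these $V^\chi\neq0$. They are
$\theta$-invariant, since $\Theta_1$ maps $V^\chi$ to $V^{\chi\circ\theta}$.

Let $\Lambda$ be the weight lattice and $W$ the Weyl group of $\g^c$. The
characters of $T$ form the group $\Lambda/(q-1)\Lambda$. As $\theta$ permutes
the fundamental weights, the invariant ones form the subgroup
$\Lambda^\theta/(q-1)\Lambda^\theta$, of order $(q-1)^r$. The sum of the
fundamental weights lies in $\Lambda^\theta$ and is moved by every $w\ne1$ in
$W$. Hence the image of this subgroup under $w-1$ has order at least a
constant times $q$. Consequently only $O(q^{r-1})$ invariant characters have a
non-trivial stabilizer in $W$.

For large $q$ we are left with at least $c_1q^r$ characters $\chi$ which have
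trivial stabilizer and satisfy $V^\chi\ne0$. By Mackey's formula the
representations $\mbox{Ind}_B^Q\chi$ are irreducible, and two of them are
equivalent only if the characters are conjugate under $W$. They occur in $V$ by
Frobenius reciprocity, and they have dimension $|Q/B|\ge q^{(d-l)/2}$. We
obtain
$$\dim V\ge c_1|W|^{-1}q^{r+(d-l)/2}=c_1|W|^{-1}q^{\beta d}\ .\qquad\Box$$

For $n$-dimensional real hyperbolic space the exponent is
$$\beta=\frac12+\frac1{2(n+1)}\quad(n\mbox{ even}),\qquad
\beta=\frac12+\frac{n-3}{2n(n+1)}\quad(n\mbox{ odd})\ .$$
On a Riemannian product the tensor product of harmonic spinors is harmonic.
Taking $\tau=1$ on each irreducible factor we conclude:

\begin{kor}\label{all}
Every symmetric space of non-compact type has closed spin quotients $M_j$,
with injectivity radius tending to infinity, whose spaces of harmonic spinors
have dimension at least $c\,\vol(M_j)^{1/2}$ for some $c>0$. In particular,
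closed hyperbolic spin manifolds with non-zero harmonic spinors exist in every
dimension $n\ge2$.
\end{kor}

\subsection{Linear growth for hyperbolic manifolds}

Let $X$ be real hyperbolic space of dimension $n\ge2$. Here separability
properties can replace the reciprocity law. We use two facts on the compact
special groups of Haglund/Wise.
\begin{enumerate}
\item A virtually compact special hyperbolic group is conjugacy separable
(Minasyan/Zalesskii \cite{MZ}).
\item A quasiconvex subgroup of a compact special hyperbolic group is a
retract of a subgroup of finite index (\cite{HW1}, see also \cite{BHW}).
\end{enumerate}

\begin{theorem}\label{linear}
Let $M$ be a closed hyperbolic $n$-manifold. Assume that $\pi_1(M)$ is
virtually compact special and is commensurated by the geodesic symmetry at
some point of $X$. Then $M$ has finite spin coverings $M_j$, $j\ge1$, such that
$\vol(M_j)=j\vol(M_1)$ and, for every twist $\tau$,
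$$\dim\ker D_{M_j}\ge2^{[n/2]-n}\,j\,\dim\tau\ .$$
The assumptions hold for all closed arithmetic hyperbolic manifolds of simplest
type, and so for all closed arithmetic ones if $n$ is even.
\end{theorem}
\pf
We take the given point as $o$ and put $t=1$, $N=2$, $\alpha=\theta$. The group
$G=Spin(n,1)$ is linear. By Selberg's lemma it contains a torsion-free lattice
$\Delta$ which projects isomorphically onto a compact special subgroup of finite
index in $\pi_1(M)$. Replacing $\Delta$ by $\Delta\cap\theta(\Delta)$ we may
assume that it is $\theta$-invariant.

The hyperbolic group $\Delta\rtimes\{1,\theta\}$ has finitely many conjugacy
classes of involutions. By 1.\ it has a normal subgroup $\Gamma\subset\Delta$
of finite index such that these classes remain distinct modulo $\Gamma$. If
$\gamma\in\Gamma$ is a cocycle, then $\gamma\theta$ is an involution congruent
to $\theta$. Hence $\gamma\theta=h\theta h^{-1}$, where we can take
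$h\in\Delta$. This means $\gamma=p(h)$. So $\Gamma$ is coherent.

Choose $1\ne x\in\Gamma$ whose axis does not pass through $o$. Then $x$ and
$\theta(x)$ have different axes. After replacing $x$ by a power, they freely
generate a $\theta$-invariant quasiconvex subgroup $H$. By 2.\ a subgroup
$\Gamma_1\supset H$ of finite index in $\Gamma$ retracts onto $H$. We replace
it by $\Gamma_1\cap\theta(\Gamma_1)$. Let $\eta_0:\Gamma_1\to H\to\Z$ send both
generators of $H$ to $1$. Then $\eta_0+\eta_0\circ\theta$ is non-zero, so it is
a multiple of a $\theta$-invariant surjection $\eta:\Gamma_1\to\Z$.

The lattices $\Gamma_j:=\eta^{-1}(j\Z)$ are coherent. Put
$M_j:=\Gamma_j\backslash X$. Since $\theta$ acts trivially on
$\Gamma_1/\Gamma_j$, it fixes all $j$ points of $M_j$ over the image of $o$ in
$M_1$. Now apply Proposition \ref{trace} with $C(1)=2^{[n/2]-n}\dim\tau$.

Cocompact arithmetic groups of simplest type are virtually compact special by
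\cite{BHW}, \cite{HW2}. The geodesic symmetry at a point given by a rational
vector lies in the rational orthogonal group of the defining quadratic form.
Therefore it commensurates the lattice. $\Box$\medskip

The order of growth cannot be improved. On all coverings of $M_1$ the elements
of the kernel satisfy an elliptic estimate $|f(x)|\le C\|f\|_{L^2}$ with one
constant $C$. This bounds the dimension of the kernel by a multiple of the
volume.

\section{The Selberg zeta function at the origin}

Let $n=2k+1\ge3$, $G=Spin(n,1)$, $K=Spin(n)$ and $\M=Spin(n-1)$. Let
$\sigma=\sigma_\nu$ be the $\M$-type with highest weight
$\nu=(\nu_1,\dots,\nu_k)$. The non-trivial element $w$ of the restricted Weyl
group changes the sign of $\nu_k$. We call $\sigma$ {\it half-integral} if all
$\nu_i$ lie in $\frac12+\Z$. In this case $w\sigma\ne\sigma$.

Let $\sigma$ be half-integral with $\nu_k>0$, and let $\tau$ be the $K$-type
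with highest weight $\nu-(\frac12,\dots,\frac12)$. By \cite{BO}, Proposition
2.1, there is a decomposition
\begin{equation}\label{lift}
s\otimes\tau=\gamma^+\oplus\gamma^-,\qquad
(\gamma^+-\gamma^-)|_\M=\sigma+w\sigma\ .
\end{equation}
The square of the $\tau$-twisted Dirac operator on $M=\Gamma\backslash X$ is a
shifted Casimir operator. So its kernel splits into two parts $V^\pm$ belonging
to $\gamma^\pm$. By \cite{BO}, Proposition 4.6, both Selberg zeta functions
$Z_S(\cdot,\sigma)$ and $Z_S(\cdot,w\sigma)$ of $M$ have order
$\dim V^+-\dim V^-$ at the origin, the centre of their functional equation.

\begin{lem}\label{minus}
We have $V^-=0$.
\end{lem}
\pf
Only those constituents of $L^2(\Gamma\backslash G)$ contribute on which
$-1\in Spin(n)$ acts by $-1$. A non-tempered Langlands quotient can be unitary
only if its $\M$-type is fixed by $w$, and $G$ has no discrete series. So these
constituents are unitary principal series $\pi_{\sigma_\mu,\lambda}$,
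$\lambda\in\R$, with half-integral $\sigma_\mu$, and such principal series are
irreducible (see \cite{Kn2}, Chapters VII, VIII, XVI).

By Frobenius reciprocity $\pi_{\sigma_\mu,\lambda}$ contributes only if
$\sigma_\mu$ occurs in $s\otimes\tau$. On its contribution $D_M^2$ acts by
\begin{equation}\label{eigen}
\lambda^2+|\nu+\rho_m|^2-|\mu+\rho_m|^2,\qquad\rho_m=(k-1,\dots,1,0)
\end{equation}
(\cite{BO}, Section 2.3). Put $\mu^+:=(\mu_1,\dots,\mu_{k-1},|\mu_k|)$. This is
a $K$-dominant weight of $s\otimes\tau$, so $\nu-\mu^+$ is a sum of positive
roots of $K$. Since $\rho_m$ is $K$-dominant as well, we get
$$|\mu+\rho_m|=|\mu^++\rho_m|\le|\nu+\rho_m|\ ,$$
with equality only for $\mu^+=\nu$. Thus (\ref{eigen}) can vanish only if
$\sigma_\mu$ is $\sigma$ or $w\sigma$. The highest weights of these two
$\M$-types have multiplicity one in $s\otimes\tau$. By (\ref{lift}) they occur
in $\gamma^+$, hence not in $\gamma^-$. $\Box$\medskip

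Thus the order at the origin equals $\dim\ker D_M$, and Theorems \ref{main} and
\ref{linear} yield

\begin{theorem}
Let $n\ge3$ be odd and let $\sigma$ be a half-integral $\M$-type. There are
closed hyperbolic spin $n$-manifolds $M_j$, with injectivity radius tending to
infinity, whose Selberg zeta functions $Z_S(\cdot,\sigma)$ vanish at the origin
to order at least
$$c\,\vol(M_j)^{\frac12+\frac{n-3}{2n(n+1)}},\qquad c>0\ .$$
For the coverings of Theorem \ref{linear} the order is at least
$c\,\vol(M_j)$.
\end{theorem}

\end{document}
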